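\documentclass[10pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,color,framed}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\definecolor{shadecolor}{rgb}{0.9,0.9,0.81}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}
\newcommand{\ov}{\mathsf p}
\newcommand{\eps}{\varepsilon}
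\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Spectra of multi-matrix models with a finite-rank external source:
supercritical, subcritical, and critical regimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider several real symmetric or Hermitian random matrices interacting
through a uniformly convex polynomial potential, with an external source of
rank $r$ acting on one of them. The interaction need not be small, and no
orthogonal polynomials are available. We prove that all three regimes of the
Baik--Ben Arous--P\'ech\'e transition are universal in this class. Above a
critical strength, exactly $r$ eigenvalues leave the bulk and fluctuate as
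those of an $r\times r$ Gaussian ensemble. Below it, the largest eigenvalue
follows the Tracy--Widom law. In a window of width $n^{-1/3}$ it follows the
$r$-parameter deformation of that law. The threshold, the position of the
outliers and all scaling constants are determined by the limiting spectral
measure alone, through the analytic continuation of its $R$-transform.
\end{abstract}

\tableofcontents

\section{Introduction}

Gibbs measures on several interacting matrices arise in large-$n$ gauge
theory, in the enumeration of colored maps, and in free probability. As in any
statistical mechanical system, a basic question is how they respond to an
external field.

Let $\cH_n$ be the space of $n\times n$ real symmetric ($\beta=1$) or Hermitian
($\beta=2$) matrices, with inner product $\Tr BB'$, and put $N:=\beta n/2$.
Fix integers $d,r\ge1$ and a polynomial $V$ in $d$ noncommuting variables. A
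\emph{source} is a matrix $A\in\cH_r$, which we extend by zeros to an element
of $\cH_n$. We consider the probability measure
\begin{equation}\label{model}
\PP_A(dX)\ \propto\ e^{-N\Tr(V(X)-AM)}\,dX,\qquad
X=(X_1,\dots,X_d)\in\cH_n^d,\quad M:=X_1,
\end{equation}
and the eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ of $M$.

For $d=1$, $\beta=2$ and $V=M^2/2$, P\'ech\'e \cite{Peche} showed that the top
of the spectrum undergoes the phase transition found by Baik, Ben Arous and
P\'ech\'e \cite{BBP} for sample covariance matrices. The natural question is how
far this transition is universal. Bertola, Buckingham, Lee and Pierce
\cite{BBLP1,BBLP2} and Baik and Wang \cite{BW} established it for one Hermitian
matrix with an analytic potential, and Wang \cite{Wang} studied rank-one
sources in the other symmetry classes. These works rest on exact formulas for
the eigenvalue distribution, which a general model with $d\ge2$ does not have.
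We show that the transition nevertheless holds, with the same limit laws, for
every $d$ and every uniformly convex $V$. The hypotheses are listed in Section
\ref{results}.

\subsection{Definition of the supercritical, subcritical, and critical regimes}

Let $\mu$ be the limiting spectral measure of $M$ without source. Put
\[
b:=\max\operatorname{supp}\mu,\qquad g(z):=\int\frac{d\mu(t)}{z-t},\qquad
a_c:=\lim_{x\downarrow b}g(x).
\]
Let $K:(0,a_c)\to(b,\infty)$ be the inverse of $g$, so that $K(a)-1/a$ is the
$R$-transform of $\mu$. No formula for $\mu$ is known in general, and the
following description of the spectral curve $x=K(a)$ is part of what we prove.

\begin{prop}\label{curve}
The number $a_c$ is finite, and there is $\sigma>0$ such that
\begin{equation}\label{sqrt}
g(b+\ell)=a_c-\sqrt{\sigma\ell}+O(\ell),\qquad\ell\downarrow0 .
\end{equation}
The function $K$ extends real-analytically to $(0,\infty)$, with $K(a_c)=b$,
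$K'(a_c)=0$ and $K''(a_c)=2/\sigma$. On $(a_c,\infty)$ we have $K'>0$, and
$K(a)\to\infty$ as $a\to\infty$. For every $a>0$,
\begin{equation}\label{Kn}
K_n(a):=\E_{aI_r}M_{11}+\frac1a\ \longrightarrow\ K(a).
\end{equation}
\end{prop}

\begin{defn}
The source $A=aI_r$ is {\bf supercritical} if $a>a_c$ and {\bf subcritical} if
$0\le a<a_c$. The {\bf critical regime} consists of the sources within
$O(n^{-1/3})$ of $a_nI_r$, where $a_n\to a_c$ is defined in \eqref{an}.
\end{defn}

\begin{example}
For $d=1$ the second branch of $g$ is $V'-g$. Thus $a_c=V'(b)/2$, and for
$a>a_c$ the point $x=K(a)$ solves $V'(x)-g(x)=a$. These are the critical value
and the outlier position of \cite{BBLP1}. For $V=M^2/2$ one has $K(a)=a+1/a$
and $a_c=\sigma=1$.
\end{example}

\subsection{The limit laws and their connection to Ward identities}

For $W\in\cH_r$ let $F_\beta(\xi;W)$ be the limit of
$\PP_A(n^{2/3}(\lambda_1-2)\le\xi)$ for $d=1$, $V=M^2/2$ and
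$A=I_r-n^{-1/3}W$. For $\beta=2$ these are the laws of \cite{BBP,Peche}.
Bloemendal and Vir\'ag, building on \cite{RRV}, proved that the limit exists
also for $\beta=1$, and described it as follows
\cite[Theorems 1.5 and 1.6]{BV2}, \cite[Theorem 1.7]{BV1}.
\begin{itemize}
\item[(F1)] $F_\beta$ is the only bounded conjugation-invariant solution on
$\R\times\cH_r$ of
\begin{equation}\label{PDE}
r\,\partial_\xi F+\tfrac2\beta\Delta_WF+\Tr\big((\xi-W^2)\nabla_WF\big)=0
\end{equation}
such that $F\to1$ as $\xi\to\infty$ with $W$ bounded below, and $F\to0$ as an
eigenvalue of $W$ tends to $-\infty$ with $\xi$ bounded above.
\item[(F2)] $F_\beta(\xi;W)$ is the probability that the diffusion
$dW_t=(\xi+rt-W_t^2)\,dt+\frac2{\sqrt\beta}\,dB_t$, $W_0=W$, never explodes.
Here $B$ is a standard Brownian motion in the Euclidean space $\cH_r$.
\item[(F3)] For $r=1$ the first boundary condition in (F1) may be replaced by
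$F(\xi;w)\to1$ as $\xi,w\to\infty$ together. The Tracy--Widom distribution
function is $F_\beta^{\rm TW}(\xi)=\lim_{w\to\infty}F_\beta(\xi;w)$.
\end{itemize}
(In \cite{BV2} the equation and the diffusion are written in the eigenvalues
of $W$.)

For several matrices without source, Figalli and Guionnet \cite{FG} proved bulk
and edge universality when the interaction is small. Convex models have been
studied on the global scale by Langevin dynamics \cite{GS}, and strong
convergence is proved in \cite{JNP} under bounds on the second derivative of
the potential. Outliers of additive perturbations of invariant ensembles were
located in \cite{BGN}. A source is equivalent to an additive perturbation only
in the Gaussian case. We are not aware of earlier fluctuation results for
\eqref{model} with a general interaction and a nonzero source.

Our approach is to derive \eqref{PDE} directly at finite $n$, with the source
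itself as the variable $W$. Rotation invariance gives an exact Ward identity
which links the corner of any equivariant matrix function to that of $M$.
Applied to the force acting on $M$, it shows that the derivative of a spectral
observable in the source is proportional to the corner of its gradient. Applied
to the projection on the top eigenvector, it closes the equation. The only
probabilistic input is concentration of the eigenvalues on the scale
$n^{-1/2}$. No local law, Dyson Brownian motion or tridiagonal model is used.

Several ideas have antecedents. In exactly solvable ensembles, Virasoro
constraints are known to give PDEs for spiked laws \cite{ADvM}, and their
relation to \eqref{PDE} with $r=1$ is discussed by Rumanov \cite{Rum}.
Convexity was used for one-matrix edge universality in \cite{KRV}. Bourgade and
Huang \cite{BH} prove universality by checking a different family of
characterizing identities. Corollary \ref{ldp} uses the tilting method of
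Guionnet and Husson \cite{GH}; see \cite{GHR} for polynomials in Gaussian
matrices, and \cite{MP} for the role of the second branch of $g$.

\subsection{Assumptions on $V$ and results}\label{results}

\begin{assumption}\label{ass}
\begin{itemize}
\item[(i)] $V$ is a self-adjoint polynomial with real coefficients.
\item[(ii)] There is $c_0>0$ such that $U(X):=\Tr V(X)$ satisfies
$\Hess U\ge c_0$ on $\cH_n^d$ for every $n$.
\item[(iii)] Under $\PP_0$ the mean spectral measure of $M$ converges to a
measure $\mu$.
\end{itemize}
\end{assumption}

Condition (iii) only serves to name the limit, since by Lemma \ref{basic} it
always holds along subsequences. Condition (ii) holds for
$\frac12\sum X_j^2+t(\sum X_j^2)^2+\sum_\alpha v_\alpha(\sum_jc_{\alpha j}X_j)$
with any $t\ge0$, any real $c_{\alpha j}$ and any convex polynomials
$v_\alpha$. Assumption \ref{ass} is in force throughout the paper.

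\begin{shaded}
\begin{thm}[Supercritical regime]\label{super}
Let $A=aI_r$ with $a>a_c$. Then $\lambda_{r+1}\to b$ in probability, and
\[
\sqrt{N/K'(a)}\,\big(\lambda_j-K_n(a)\big)_{1\le j\le r}
\]
converges in law to the eigenvalues of a random $H\in\cH_r$ with density
proportional to $e^{-\Tr H^2/2}$.
\end{thm}

\begin{thm}[Subcritical regime]\label{sub}
There is a sequence $b_n\to b$, independent of $a$ and $r$, such that for
$0\le a<a_c$ and $\xi\in\R$,
\[
\PP_{aI_r}\big((\sigma n^2)^{1/3}(\lambda_1-b_n)\le\xi\big)\longrightarrow
F_\beta^{\rm TW}(\xi).
\]
\end{thm}

\begin{thm}[Critical regime]\label{crit}
There is a sequence $a_n\to a_c$ such that, for
$A=a_nI_r-(\sigma/n)^{1/3}W$,
\[
\PP_A\big((\sigma n^2)^{1/3}(\lambda_1-K_n(a_n))\le\xi\big)\longrightarrow
F_\beta(\xi;W),
\]
uniformly for $(\xi,W)$ in compact subsets of $\R\times\cH_r$.
\end{thm}
\end{shaded}

The source also gives information on the model without source. Let
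$\bar g:(b,\infty)\to(a_c,\infty)$ be the inverse of the increasing branch of
$K$. It is the continuation of $g$ around the branch point $b$.

\begin{cor}\label{ldp}
Under $\PP_0$, $\lambda_1$ satisfies a large deviation principle with speed $n$
and rate function $I(x)=\frac\beta2\int_b^x(\bar g-g)$ for $x\ge b$, and
$I(x)=\infty$ for $x<b$.
\end{cor}

\begin{remark}
The rank is fixed here, whereas \cite{BBLP1,BBLP2} let it grow for $d=1$,
$\beta=2$. Convexity cannot simply be dropped, since already for $d=1$ a
non-convex potential can make the outliers jump \cite{BW,BBLP1}.
\end{remark}

\section{The spectral curve}

We write $|\cdot|$ for the Hilbert--Schmidt norm, $\|\cdot\|$ for the operator
norm, $\tr=n^{-1}\Tr$, and $[B]$ for the upper left $r\times r$ corner of $B$.
Scalars are identified with scalar matrices, and $\E=\E_A$. Sources may depend
on $n$ but stay in a bounded set, on which all estimates are uniform. An event
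holds \emph{with overwhelming probability} (w.o.p.) if its complement has
probability $O(n^{-D})$ for every $D$. The variables we integrate have
polynomially bounded moments, so such complements contribute $O(n^{-D})$ to
expectations. We omit these terms.

\subsection{Concentration and the effective force}

By the Bakry--\'Emery criterion \cite{BGL}, a measure with density $e^{-N\cU}$
and $\Hess\cU\ge c_0$ satisfies a logarithmic Sobolev inequality with constant
$O(1/n)$. Hence Lipschitz functions have Gaussian tails, and for $q\ge2$
\cite{AS}
\begin{equation}\label{conc}
\|\Phi-\E\Phi\|_{L^q}\le C_q\,n^{-1/2}\,\|\,|\nabla\Phi|\,\|_{L^q}.
\end{equation}
Put $\sR_n(A):=\E[M]$ and $m:=[M]-\sR_n(A)$. Differentiating \eqref{model}
and using \eqref{conc} for $m$ gives
\begin{equation}\label{deriv}
\nabla_A\E\Phi=N\,\E(\Phi m),\qquad
|\nabla_A\E\Phi|\le Cn^{1/2}(\Var\Phi)^{1/2}.
\end{equation}

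\begin{lemma}\label{basic}
We have $\PP_A(\max_j\|X_j\|>C+t)\le e^{-cn(1+t^2)}$ for $t\ge0$ and large $n$.
The law of $M$ has density proportional to $e^{-N(\cU(M)-\Tr AM)}$, where $\cU$
is smooth, conjugation-invariant and independent of $A$. Moreover:
\begin{itemize}
\item[\rm(H)] $\Hess\cU\ge c_0$; the variable $\|M\|+\|\Hess\cU(M)\|$ is at
most $C$ w.o.p.\ and is bounded in every $L^q$; and the spectral measure of $M$
tends to $\mu$ in probability.
\end{itemize}
\end{lemma}

\begin{proof}
The minimizer $X^*$ of $U$ satisfies $|X^*|\le|\nabla U(0)|/c_0\le C\sqrt n$.
Integration by parts gives
$c_0\E_0|X-X^*|^2\le\E_0\av{\nabla U,X-X^*}\le Cn$. By invariance $\E_0X_j$ is
scalar, so it has bounded norm. By \eqref{deriv}, $|\E_AX-\E_0X|\le C$. The tail
bound follows from concentration of $u^*X_ju$ and a union bound over a net of
unit vectors $u$.

Integrating out $X_2,\dots,X_d$ defines $\cU$. Pr\'ekopa's theorem gives
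$\Hess\cU\ge c_0$, and
\[
\Hess\cU=\E(\Hess_MU\mid M)-N\Cov(\nabla_MU\mid M)
\le\E\big(C(1+\max_j\|X_j\|)^{\deg V}\mid M\big).
\]
With the tail bound and Markov's inequality this gives the bounds in (H).
Finally, for Lipschitz $\phi$ the function $\tr\phi(M)$ is
$O(n^{-1/2})$-Lipschitz. It therefore concentrates at speed $n^2$, and by
\eqref{deriv} the source changes its mean by $O(n^{-1/2})$.
\end{proof}

We call $Y:=\nabla\cU(M)$ the \emph{effective force}. It is equivariant under
conjugation and commutes with $M$, so $M=\sum\lambda_i\Pi_i$ and
$Y=\sum y_i\Pi_i$ with the same rank-one projections. Equivariance shows that
$\Hess\cU$ maps $M\Omega-\Omega M$ to $Y\Omega-\Omega Y$ for skew-adjoint
$\Omega$. Hence
\begin{equation}\label{bilip}
c_0\le\frac{y_i-y_j}{\lambda_i-\lambda_j}\le\|\Hess\cU(M)\|.
\end{equation}
In particular $y_1$ is the largest eigenvalue of $Y$, and
$|\nabla y_1|\le\|\Hess\cU\|$. Since $\E Y=A$, \eqref{conc} and \eqref{bilip}
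give $\|Y\|\le C$ w.o.p.

\subsection{Ward identities}

For $A\ge c>0$ put $\sK=\sK_n(A):=\sR_n(A)+A^{-1}$ and
$\tilde m:=A^{-1}mA$. By symmetry $\sR_n(A)$ commutes with $A$.

\begin{lemma}
For locally Lipschitz $\Phi(M)$, and for $Q=(x-M)^{-1}$ bounded on the support
of $\Phi$,
\begin{align}
\E\,\Phi(Y-A)&=N^{-1}\E\nabla\Phi,\label{T}\\
\E\,\Phi\tr(Y-A)Q&=\E\,\Phi\Big\{(\tr Q)^2+\frac{2-\beta}{\beta n}\tr Q^2\Big\}
+N^{-1}\E\tr(Q\nabla\Phi).\label{L}
\end{align}
If $\Phi$ is a measurable function of the eigenvalues and $h=\sum h_i(\lambda)\Pi_i$,
then
\begin{equation}\label{R}
\E\,\Phi\{[h]-\tr h\}=\E\,\Phi\{A[Mh]-[M]A[h]\}.
\end{equation}
Equivalently, for $A>0$ and any scalar $x$,
\begin{equation}\label{W}
\E\,\Phi\,[(x-M)h]=\E\,\Phi\{(x-\sK-\tilde m)[h]+A^{-1}\tr h\}.
\end{equation}
\end{lemma}

\begin{proof}
The first two identities are integrations by parts; the vector field $Q$ has
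divergence $\frac\beta2(\Tr Q)^2+(1-\frac\beta2)\Tr Q^2$. Given the
eigenvalues, $M=O^*\Lambda O$, where $O$ has density proportional to
$e^{N\Tr AM}$ with respect to Haar measure. Differentiate the Haar integral of
$\Omega h\,e^{N\Tr AM}$ along $O\mapsto Oe^{t\Omega}$, and sum over an
orthonormal basis of skew-adjoint $\Omega$. For $\beta=1,2$,
\[
\sum_\Omega\Omega(h\Omega-\Omega h)=N(h-\tr h),\qquad
\sum_\Omega\Tr\big(A(M\Omega-\Omega M)\big)\Omega=MA-AM .
\]
So $h-\tr h$ and $(AM-MA)h$ have the same conditional mean. Take corners.
\end{proof}

We also need the spherical integral
$J(A,\lambda):=\int e^{N\Tr AO^*\Lambda O}dO$ and its mean
$Z(A):=\E_0J(A,\lambda)$. The eigenvalue law under $\PP_A$ has density $J/Z$
with respect to that under $\PP_0$, and
\[
\partial_{\lambda_i}\log J=N\kappa_i,\qquad
\kappa_i:=\E(\Tr A\Pi_i\mid\lambda).
\]
With $\nu:=N-1-\beta(r-1)/2$, define for $A>0$
\begin{equation}\label{Psi}
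\Psi_x(A):=\nu\log\det A-Nx\Tr A+\log Z(A),\qquad
\nabla\Psi_x(A)=N(\sK_n(A)-x)+O(\|A^{-1}\|).
\end{equation}

\subsection{Estimates at the edge}\label{edge}

In this subsection $A\ge0$, and only invariance and (H) are used. Fix
\[
\eta:=n^{-0.49}.
\]
Call a deterministic pair $(\bar\lambda,\bar y)$ \emph{admissible} if
$|\lambda_1-\bar\lambda|+|y_1-\bar y|\le n^{-0.495}$ w.o.p. By \eqref{conc},
$\lambda_1$, $y_1$ and $[M]$ are within $n^{-0.499}$ of their means w.o.p., so
$(\E\lambda_1,\E y_1)$ is admissible. For an admissible pair and
$\eta\le\ell\le1$ put
\begin{gather*}
z:=\bar\lambda+\eta,\quad\omega:=\bar y+\eta,\quad
G_\ell:=(\bar\lambda+\ell-M)^{-1},\quad G:=G_\eta,\quad f:=(\omega-Y)G,\\
g_\ell:=\E\tr G_\ell,\qquad\tau:=\E\tr f,\qquad\sigma_n:=\E\tr fG .
\end{gather*}
Strictly speaking, $G_\ell$ is $1/\max(\bar\lambda+\ell-M,\ell/2)$, which is
globally Lipschitz and equals the resolvent w.o.p. By \eqref{bilip}, w.o.p.
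\begin{equation}\label{f}
Y=\omega-(z-M)f,\qquad c\le f\le C,\qquad
\delta f=(f\,\delta M-\delta Y)G,\quad|\delta Y|\le C|\delta M|,
\end{equation}
where $\delta$ denotes a first-order variation.

\begin{lemma}\label{rough}
W.o.p.\ $\tr G\le C$, $|\tr G_\ell-g_\ell|\le n^{-0.26}$ and
$|\tr f-\tau|\le\eta$. Also $c\le g_\eta\le\omega/2$, and
\begin{equation}\label{loop}
g_\ell^2-\omega g_\ell+\tau=(\ell-\eta)\,\E\tr fG_\ell+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{L}, $g_\ell^2\le\E\tr YG_\ell\le Cg_\ell$, so $g_\ell\le C$. We have
$|\nabla\tr G_\ell|^2=n^{-1}\tr G_\ell^4\le Cn^{-1}\eta^{-3}\tr G_\ell$. Thus
\eqref{conc} first bounds $\tr G_\ell$ in every $L^q$, and then gives
$\|\tr G_\ell-g_\ell\|_{L^q}\le C_qn^{-0.265}$. By \eqref{f},
$|\nabla\tr f|\le Cn^{-1}|G|\le C(n\eta)^{-1/2}$, which gives the bound on
$\tr f$. Now \eqref{L} reads $\E\tr YG_\ell=g_\ell^2+O(\eta)$, because
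$1/(n\eta)\le\eta$. Inserting
$YG_\ell=\omega G_\ell-f+(\ell-\eta)fG_\ell$ gives \eqref{loop}.

The eigenvalue density is proportional to
$e^{-N\cU}J\prod_{i<j}(\lambda_i-\lambda_j)^\beta$. Its derivative in
$\lambda_1$ integrates to zero, and $\kappa_1\ge0$. Hence
\[
\E y_1\ge\frac2n\,\E\sum_{j>1}\frac1{\lambda_1-\lambda_j}\ge2g_\eta-\frac C{n\eta},
\]
so $2g_\eta\le\omega$. Finally $g_\eta\ge c$ since $\|M\|\le C$.
\end{proof}

\begin{lemma}\label{fine}
Suppose that
\begin{equation}\label{E}
|g_\eta-\omega/2|\le C\sqrt\eta .
\end{equation}
Then $|g_\ell-\omega/2|\le C\sqrt\ell$, $\tau=\omega^2/4+O(\eta)$, and w.o.p.
\begin{equation}\label{fineconc}
\tr G^2\le C\eta^{-1/2},\qquad|\tr f-\tau|\le n^{-0.87},\qquad
|\tr G-g_\eta|+|\tr fG-\sigma_n|\le n^{-0.38}.
\end{equation}
Moreover \eqref{sqrt} holds with some $\sigma>0$, and $\bar\lambda\to b$,
$\omega/2\to a_c$, $\sigma_n\to\sigma$.
\end{lemma}

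\begin{proof}
Equation \eqref{loop} at $\ell=\eta$ gives the claim on $\tau$. For general
$\ell$ it then reads $(g_\ell-\omega/2)^2=\ell\,\E\tr fG_\ell+O(\eta)\le C\ell$.
Since $0\le\sigma_n-\E\tr fG_\ell\le C(g_\eta-g_\ell)$,
\begin{equation}\label{sq2}
(g_\ell-\omega/2)^2=\sigma_n\ell+O(\ell^{3/2}+\eta),\qquad c\le\sigma_n\le C.
\end{equation}
Next, $\eta\tr G^2\le C(\tr G_\eta-\tr G_{2\eta})\le C\sqrt\eta$ w.o.p. Hence
$|\nabla\tr f|\le Cn^{-1/2}\eta^{-1/4}$, and the gradients of $\tr G$ and
$\tr fG$ are at most $Cn^{-1}|G^2|\le Cn^{-1/2}\eta^{-5/4}$. By \eqref{conc}
this proves \eqref{fineconc}.

Let $(\lambda_*,\omega_*,\sigma_*)$ be a limit point of
$(\bar\lambda,\omega,\sigma_n)$. Then $\lambda_*\ge b$, and \eqref{sq2} gives
$(g(\lambda_*+\ell)-\omega_*/2)^2=\sigma_*\ell+O(\ell^{3/2})$. So $g$ is not
analytic at $\lambda_*$, which forces $\lambda_*=b$. As $g$ is decreasing,
\eqref{sqrt} follows, and it determines $\omega_*$ and $\sigma_*$.
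\end{proof}

To verify \eqref{E} for weak sources we probe $M$ with an independent vector
$v\in\R^n$ or $\C^n$, with density proportional to $e^{-N|v|^2}$. Write
$\av B=v^*Bv$ and $Q=(x-M)^{-1}$. Put $q(x):=\av Q$ if $\lambda_1<x$, and
$q(x):=+\infty$ otherwise. A \emph{test function} is a smooth $\psi$ with
$|\psi'|+|\psi''|=O((1+q^2)^{-1})$ and $\psi(+\infty)=0$. Terms containing
$\psi'$ or $\psi''$ are zero when $q=\infty$.

\begin{lemma}\label{ric}
Let $A=aI_r$ with $a\ge0$, and suppose that
\begin{equation}\label{S}
1-a(\E\lambda_1-\E M_{11})\ge c>0 .
\end{equation}
Then $\max_i\kappa_i\le C/n$ w.o.p., condition \eqref{E} holds, and for test
functions $\psi$
\begin{equation}\label{FP}
-\frac1n\frac d{dx}\E\psi(q)=\E\Big(\psi'(q)\big\{q^2-\omega q+\tr f
+(z-x)\av{fQ}+O(q/n)\big\}+\frac1N\psi''(q)\av{fQ}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The trace of \eqref{R} with $h=\Pi_i$ says that
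$\Tr((1-a\lambda_i+a[M])[\Pi_i])$ has conditional mean $r/n$ given $\lambda$.
The first factor is at least $c/2$ w.o.p., which bounds $\kappa_i$.

For \eqref{FP} we may assume by approximation that $\psi'$ has compact support.
Along the lines $M+tvv^*$ and $M+t$, the variable $q$ increases continuously to
$+\infty$, so $\psi(q)$ is smooth on almost all of them. Integrate by parts
along these lines, and in $v$ along the field $Bv$, where $B=B(M)$ is
self-adjoint:
\begin{gather*}
N\E\psi\av{Y-A}=\E\psi'q^2,\qquad
N\E\psi\tr(Y-A)=-\frac1n\frac d{dx}\E\psi,\\
N\E\psi\,(\av B-\tr B)=\E\psi'\operatorname{Re}\av{BQ}.
\end{gather*}
With $B=Y-A$ these give
$-\frac1n\frac d{dx}\E\psi=\E\psi'(q^2-\av{YQ}+\operatorname{Re}\av{AQ})$.
The coordinates $v_i$ of $v$ in the eigenbasis are independent of $M$.
Averaging over their phases and over the eigenvectors replaces $\av{AQ}$ by
$\sum\kappa_i|v_i|^2/(x-\lambda_i)=O(q/n)$. Also
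$\av{YQ}=\omega q-\av f-(z-x)\av{fQ}$. The third identity, with $\psi'$ in place
of $\psi$ and $B=f$, now gives \eqref{FP}.

Suppose that $g_\eta\le\omega/2-k\sqrt\eta$ for a large constant $k$. Fix a
smooth $\theta\ge0$ supported in $[0,1]$ with $\int\theta^4=1$, and let
$\psi(q)=\int_{(q-\omega/2)/\sqrt\eta}^\infty\theta^4$. Let $z-2\eta\le x\le z$.
On the support of $\psi'$, by Lemma \ref{rough}, the braces in \eqref{FP} equal
\[
(q-\omega/2)^2-(g_\eta-\omega/2)^2+O(\eta)\le-\eta .
\]
Therefore
\[
-\frac d{dx}\E\psi\ge\E(n\sqrt\eta\,\theta^4-C\eta^{-1}\theta^3)
\ge-C\eta^{-1}(n\eta^{3/2})^{-3},
\]
and $\E\psi(q(z-2\eta))\ge\E\psi(q(z))-o(1)$. The left side tends to $0$, since
$\lambda_1>z-2\eta$ w.o.p. But $q(z)=\av G$ w.o.p., and $\av G$ has mean
$g_\eta$ and variance $O(n^{-0.53}+1/(n\eta))=o(\eta)$. So the right side tends
to $1$. This contradiction and Lemma \ref{rough} prove \eqref{E}.
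\end{proof}

Condition \eqref{S} is trivial for $a=0$. Thus \eqref{sqrt} is proved, and so
is the following statement.

\begin{cor}\label{noout}
In every conjugation-invariant ensemble satisfying {\rm(H)}, $\E\lambda_1\to b$.
\end{cor}

\subsection{Continuation past the edge}

The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{analytic}
Every sequence of values of $n$ has a subsequence along which
$\sR_n(A)\to R(A)$ locally uniformly on $\cH_r$. Here $R:\R\to\R$ is
real-analytic and acts by functional calculus. Along this subsequence, for
$a\in\R$ and uniformly for bounded $B\in\cH_r$,
\begin{equation}\label{expand}
\sR_n(a+B/\sqrt N)=\sR_n(a)+R'(a)B/\sqrt N+o(n^{-1/2}).
\end{equation}
\end{prop}

For small $a>0$ the point $x=K_n(a)$ is w.o.p.\ far to the right of the
spectrum. Identity \eqref{W} with $\Phi=1$ and $h=(x-M)^{-1}$ (truncated as
above) then gives $g(R(a)+1/a)=a$ in the limit. So $R(a)+1/a$ is the analytic
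continuation of $K$. In particular $R$ depends neither on the subsequence nor
on $r$, and \eqref{Kn} holds. Inverting \eqref{sqrt} gives
$K(a)=b+(a-a_c)^2/\sigma+O(|a-a_c|^3)$. This proves Proposition \ref{curve},
except for the behavior of $K$ on $(a_c,\infty)$, which we obtain in the next
section.

\section{The supercritical regime}

\subsection{Location of the outliers}

\begin{lemma}\label{loc}
Let $a>a_c$ with $K(a)>b$, and let $A\to aI_r$. Then $\lambda_j\to K(a)$ for
$j\le r$, $\lambda_{r+1}\to b$, and
$[\Pi_1+\dots+\Pi_r]\to\rho:=1-g(K(a))/a>0$, all in probability.
\end{lemma}

\begin{proof}
For nonreal $x$, \eqref{W} with $h=(x-M)^{-1}$ and \eqref{conc} give
\[
[(x-M)^{-1}]\longrightarrow\frac{1-g(x)/a}{x-K(a)}\,I_r .
\]
So the corner of the spectral projection onto a small interval around $K(a)$
tends to $\rho I_r$. Here $\rho>0$ because $g(K(a))<a_c$. The interval thus
contains at least $r$ eigenvalues.

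Let $M'$ be $M$ with its first $r$ rows and columns deleted. Its law is
conjugation-invariant. It is a marginal of $\PP_A$, so the proof of Lemma
\ref{basic} and interlacing show that it satisfies (H) with the same $\mu$. By
Corollary \ref{noout}, $\lambda_{r+1}\le\lambda_1(M')\to b$. The matching lower
bound follows from convergence of the spectral measure.
\end{proof}

\subsection{The outlier matrix and proof of Theorem \ref{super}}

Let $a$ be as in Lemma \ref{loc} and $x=K_n(a)$. Write $M=O^*\Lambda O$ with
$\Lambda=\Lambda_1\oplus\Lambda_2$, where $\Lambda_1$ carries the top $r$
eigenvalues. Split the first $r$ columns of $O$ accordingly into blocks $O_1$
and $O_2$. Under Haar measure, $O_2$ has density proportional to
$\det(1-O_2^*O_2)^{\beta/2-1}$ on $\{O_2^*O_2<1\}$, and the conditional law of
$O_1$ is invariant under left rotations. Put
\[
T=O_2A^{1/2},\qquad S=T^*T,\qquad O_1A^{1/2}=\Theta(A-S)^{1/2},\qquad
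H=\Theta^*(\Lambda_1-x)\Theta,
\]
with $\Theta$ orthogonal or unitary. The eigenvalues of $H$ are $\lambda_j-x$,
$j\le r$, and
\[
\Tr AM=x\Tr A+\Tr(A-S)H+\Tr T^*(\Lambda_2-x)T .
\]
Hence, under $\PP_A$, the triple $(\lambda,\Theta,T)$ has density
\begin{equation}\label{expfam}
e^{N\Tr AH-\Psi_x(A)}\det(A-S)^{\beta/2-1}\,\mathbf 1_{S<A}
\end{equation}
with respect to a measure that does not depend on $A$.

Compare $A=a$ with $A'=a+B/\sqrt N$. Since
$A-S=A^{1/2}[\Pi_1+\dots+\Pi_r]A^{1/2}$, the event
$\mathcal G=\{S\le a-a\rho/2\}$ has probability $1-o(1)$ under both laws. On
$\mathcal G$ the ratio of the determinants in \eqref{expfam} tends to $1$
uniformly. By \eqref{Psi} and \eqref{expand},
\[
\E_a\big(e^{\sqrt N\Tr BH}\mathbf 1_{\mathcal G}\big)
=(1+o(1))\,e^{\Psi_x(A')-\Psi_x(a)}\longrightarrow e^{K'(a)\Tr B^2/2}
\]
for every $B\in\cH_r$. Therefore $K'(a)\ge0$, and $\sqrt NH$ converges in law
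to $\sqrt{K'(a)}$ times a standard Gaussian element of $\cH_r$.

Suppose $K'(a)=0$. Then $\Phi=\arctan(\sqrt n\Tr H)$ tends to $0$ in $L^2$.
Since $\Var Y_{11}=O(1/n)$, we get $N\E\Phi(Y_{11}-a)=o(\sqrt n)$. But by
\eqref{T} and Lemma \ref{loc} this quantity is
$\E(\nabla\Phi)_{11}=\sqrt n(\rho+o(1))$. So $K'(a)>0$ whenever $a>a_c$ and
$K(a)>b$. As $K>b$ just to the right of $a_c$, both inequalities hold on all of
$(a_c,\infty)$. Theorem \ref{super} follows.\qed

\subsection{Proof of Corollary \ref{ldp}}

Take $r=1$. Translate $M_{11}$ by $t$ in the integral $Z(a)$ and apply Jensen's
inequality. Since $\E_0\nabla U=0$, this gives
$N^{-1}\log Z(a)\ge a(t+\sR_n(0))-C_t$. The left side tends to $\int_0^aR$, and
$R$ is nondecreasing by convexity of $\log Z$. As $t$ is arbitrary,
$K(a)\to\infty$. This completes the proof of Proposition \ref{curve}.

Guionnet and Ma\"ida \cite{GM} proved the following. If the spectral measure
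tends to $\mu$, $\lambda_n$ converges, and $\lambda_1\to x$ with $g(x)<a$, then
\[
N^{-1}\log J(a,\lambda)\to j(a,x):=ax-1-\log a-\int\log(x-t)\,d\mu(t).
\]
The function $j(a,K(a))-\int_0^aR$ tends to $0$ as $a\downarrow0$. Its
derivative is $(a-g(K(a)))K'(a)$, which vanishes for $a<a_c$. For $a>a_c$ the
function therefore equals $\frac2\beta I(K(a))$.

Fix $x>b$ and $a=\bar g(x)$. Let $\mathcal E$ be the event that
$|\lambda_1-x|\le\delta$, that $\|M\|\le k$, and that the spectral measure is
within $\delta$ of $\mu$ in the bounded-Lipschitz metric. For large $k$,
$\PP_a(\mathcal E)\to1$ by Theorem \ref{super}. On $\mathcal E$ we have
$n^{-1}\log(J/Z)\to I(x)$ uniformly, as $n\to\infty$ and then $\delta\to0$. So
$n^{-1}\log\PP_0(\mathcal E)\to-I(x)$ in the same limit. By Lemma \ref{basic}
and its proof, the last two conditions in $\mathcal E$ can be dropped when $k$
is large, $\lambda_1$ is exponentially tight, and values below $b$ have
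superexponentially small probability. Since $\lambda_1\to b$, the corollary
follows.\qed

\section{The subcritical regime}

\subsection{Removal of the source}

Let $0<a<a_c$. The function $1-s(b-R(s))=s(K(s)-b)$ is at least some
$3\delta>0$ on $[0,a]$. So \eqref{S} holds for the source $sI_r$, $s\le a$,
whenever $\E_s\lambda_1\le b+\delta/a$. In that case Lemmas \ref{ric} and
\ref{fine} improve the bound to $\E_s\lambda_1=b+o(1)$. By continuity in $s$,
starting from $s=0$, conditions \eqref{S} and \eqref{E} hold at $s=a$.

By the logarithmic Sobolev inequality, the relative entropy of the eigenvalue
law under $\PP_a$ with respect to that under $\PP_0$ is at most
$Cn\,\E_a\sum\kappa_i^2\le C$. So two eigenvalue events, one of probability
$1-o(1)$ under $\PP_0$ and the other under $\PP_a$, must intersect. Apply this
to $\lambda_1$ and $y_1$: the pair $(\E_0\lambda_1,\E_0y_1)$ is admissible for
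$\PP_a$ too. We use this pair. Apply it next to \eqref{fineconc}: the source
changes $\tau$ by $O(n^{-0.87})$ and $\sigma_n$ by $O(n^{-0.38})$. We may thus
give $\tau$ and $\sigma_n$ their values at $a=0$, and define $b_n$ by
\[
\sigma_n(z-b_n)=\omega^2/4-\tau .
\]
Then $b_n=z+O(\eta)\to b$.

\subsection{The Fokker--Planck equation and proof of Theorem \ref{sub}}

By \eqref{fineconc} and the moment bounds for Gaussian quadratic forms,
$\av G=g_\eta+O(n^{-0.37})$ and $\av{fG}=\sigma_n+O(n^{-0.37})$ w.o.p. If
$\lambda_1<x\le z$, then $Q\ge G$, so $0\le\av{f(Q-G)}\le C(q-\av G)$. Hence
$\av{fQ}=\sigma_n+O(\sqrt\eta+|q-\omega/2|)$. For $z-C\eta\le x\le z$, the
braces in \eqref{FP} are therefore
\[
(q-\omega/2)^2-\sigma_n(x-b_n)+O(\eta^{3/2}+\eta|q-\omega/2|).
\]
Note that $\eta^{3/2}=o(n^{-2/3})$. Put $x=b_n+(\sigma_nn^2)^{-1/3}\xi$ and
$q=\omega/2+(\sigma_n/n)^{1/3}p$, and let $\xi_n$ correspond to $x=z$. Equation
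\eqref{FP} becomes
\begin{equation}\label{FP2}
-\partial_\xi\E\psi(p)=\E\Big(\psi'(p)(p^2-\xi+e_1)+\tfrac2\beta\psi''(p)(1+e_2)\Big),
\qquad|e_1|+|e_2|\le Cn^{-0.06}(1+|p|).
\end{equation}
Three test functions give the boundary conditions.

(a) Take $\psi=\operatorname{arccot}$. For $x\in[z-\eta/2,z]$ we have $p<\infty$
w.o.p., so $\partial_\xi\E\psi\ge1/4$ wherever in addition $\xi\le-20$. Since
$\psi$ is bounded and this interval has diverging length in $\xi$, we conclude
that $\xi_n\to\infty$.

(b) Take $\psi'=-\chi(p/k)p^{-2}$, where $\chi$ is a smooth cutoff vanishing on
$[-1,1]$ and equal to $1$ outside $[-2,2]$. Then $0\le\psi\le2/k$. For
$|\xi|\le L$ and large $k$,
$\partial_\xi\E\psi\ge\frac12\PP(2k\le|p|<\infty)-Ck^{-2}$. Hence
\begin{equation}\label{tight}
\int_{-L}^L\PP(2k\le|p(\xi)|<\infty)\,d\xi\le C_L/k .
\end{equation}

(c) Take $\psi'=-\theta(p-1)^4$, with $\theta$ as in Lemma \ref{ric}. For
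$10\le\xi\le\xi_n$ we get
$-\partial_\xi\E\psi\ge\E(\xi\theta^4/2-C\theta^3)\ge-C\xi^{-3}$. Since
$g_\eta\le\omega/2$, we have $p(\xi_n)\le1$ w.o.p. Hence
$\PP(p(\xi)\le2)\ge1-C\xi^{-2}-o(1)$.

The functions $F_n(\xi;w)=\PP(p(\xi)\le w)$ are nondecreasing in both
variables. Let $F$ be an almost everywhere limit along a subsequence. Using
\eqref{FP2} with compactly supported $\psi'$, and $\E\psi(p)=-\int\psi'F_n\,dw$,
we see that $F$ solves \eqref{PDE} with $r=1$ in the sense of distributions. By
parabolic regularity $F$ is smooth. By (b), (c) and monotonicity it satisfies
the boundary conditions in (F3), so $F=F_\beta$. Finally
$\PP(\lambda_1<x)=F_n(\xi;2k)+\PP(2k<p<\infty)$. By \eqref{tight} this converges
to $F^{\rm TW}_\beta$ in $L^1_{\rm loc}$, and by monotonicity it converges
pointwise. Since $\sigma_n\to\sigma$, Theorem \ref{sub} follows.\qed

\section{The critical regime}

\subsection{The critical window}

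Let $A=\operatorname{diag}(\alpha_1,\dots,\alpha_r)\ge c$. By symmetry, $\sK$
and the means of corners of equivariant matrices are diagonal. Identity
\eqref{W} with $\Phi=1$, $h=f$ and $x=z$ reads
\begin{equation}\label{Wf}
\omega-A=(z-\sK)\E[f]+\tau A^{-1}-\E\,\tilde m[f].
\end{equation}
Eliminating $\tau$ by \eqref{loop} gives, for every $j$,
\begin{equation}\label{quad}
\alpha_j(z-\sK_{jj})\,\E f_{jj}
=(\omega/2-g_\eta)^2-(\omega/2-\alpha_j)^2+O(\eta).
\end{equation}
For $A=aI_r$ with $a>a_c$, Theorem \ref{super} and \eqref{conc} show that the
left side tends to $0$ and that $g_\eta\to g(K(a))<a$. (The outliers contribute
$O(1/(n\eta))$ to $g_\eta$.) Hence $\E_ay_1\to a+g(K(a))<2a$. On the other hand
$\E_0y_1\to2a_c>0$. By continuity there is a bounded positive sequence $a_n$
with
\begin{equation}\label{an}
a_n=\tfrac12\,\E_{a_nI_r}\,y_1 .
\end{equation}
This is the analogue of the one-matrix formula $a_c=V'(b)/2$. By Lemma
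\ref{rough}, $a_n\ge c$. The \emph{window} is the set $|A-a_n|\le Ln^{-1/3}$,
for an arbitrary fixed $L$. In it, \eqref{deriv} shows that every admissible
pair has $\omega/2=a_n+O(n^{-1/3})$. We abbreviate $\Pi=\Pi_1$.

\begin{lemma}\label{window}
For $A$ in the window and any admissible pair, \eqref{E} holds. In particular
$a_n\to a_c$. With $\gamma:=\sigma_n/a_n$,
\begin{equation}\label{apriori}
|z-\sK|\le C\eta,\qquad\E\Tr[G_\ell]\le C\ell^{-1/2},\qquad
\E\big|[f]-\gamma\big|\le Cn^{-1/5}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $A$ diagonal. W.o.p.\ $\|\tilde m\|\le\eta$ and
$z-\lambda_1\le2\eta$. The trace of \eqref{W} with $\Phi=1$, $h=\Pi$, $x=z$ thus
gives $\sum_j(z-\sK_{jj}-3\eta)\E\Pi_{jj}\le-c/n$. So $z-\sK_{jj}\le3\eta$ for
some $j$. For this $j$, \eqref{quad} gives \eqref{E}, since
$(\omega/2-\alpha_j)^2=O(n^{-2/3})$. For all $j$, \eqref{quad} and $f\ge c$ then
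give the first bound in \eqref{apriori}.

The trace of \eqref{W} with $h=G_\ell$ and $x=\bar\lambda+\ell$ gives
\[
(\ell-C\eta)\,\E\Tr[G_\ell]\le\Tr(1-g_\ell A^{-1})\le C\sqrt\ell .
\]
This is the second bound for $\ell\ge2C\eta$. For smaller $\ell$ use
$G_\ell\le C'G_{2C\eta}$.

With $h=fG$ and $x=z$, \eqref{W} now gives
$\E[f]=\sigma_nA^{-1}+O(\eta\,\E\Tr[G])=\gamma+O(\sqrt\eta)$. To bound the
fluctuation of $[f]$, let $\ell=n^{-2/5}$ and $f_\ell=(\omega-Y)G_\ell$. Then
$0\le f-f_\ell\le C\ell G_\ell$, so $\E|[f-f_\ell]|\le C\sqrt\ell=Cn^{-1/5}$.
As in \eqref{f}, $|\nabla(f_\ell)_{ij}|^2\le C(G_\ell^2)_{jj}$. For $i,j\le r$,
\eqref{conc} then gives $\Var(f_\ell)_{ij}\le Cn^{-1}\ell^{-3/2}=Cn^{-2/5}$.
\end{proof}

The next lemma is the key step. It says that, for the eigenvalues, changing the
source by $B$ has the same effect as adding $B/\gamma$ to $M$. For a Gaussian
potential this is exact.

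\begin{lemma}\label{response}
Let $A$ be in the window. Let $\Phi$ be a locally Lipschitz function of the
eigenvalues with $|\Phi-\E\Phi|\le\varrho$ w.o.p. Then
\begin{equation}\label{resp}
\gamma\,\nabla_A\E\Phi=\E[\nabla\Phi]+O(\varrho\,n^{0.31}).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Phi^\circ=\Phi-\E\Phi$. By \eqref{T}, \eqref{f} and \eqref{W},
\[
N^{-1}\E[\nabla\Phi]=\E\,\Phi^\circ[Y]
=\E\,\Phi^\circ\{\tilde m[f]-(z-\sK)([f]-\gamma)-A^{-1}(\tr f-\tau)\}.
\]
W.o.p.\ $|m|\le\eta$ and $|\tilde m-m|\le Cn^{-1/3}\eta$. By \eqref{apriori} and
\eqref{fineconc}, the right side is $\gamma\,\E\Phi m+O(\varrho\,\eta n^{-1/5})$.
Multiply by $N$ and use \eqref{deriv}.
\end{proof}

We can now make all constants independent of $A$. Let $\Phi$ be $\lambda_1$ or
$y_1$, so that $\varrho=n^{-0.499}$ and $|\nabla\Phi|\le C$ w.o.p. Identity
\eqref{W} with weight $1$, $h=(\nabla\Phi)G$ and $x=z$ gives
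\begin{equation}\label{overlap}
|\E[\nabla\Phi]|\le C\eta\,\E\Tr[G]+Cn^{-1}\E|G|\le C\sqrt\eta .
\end{equation}
By \eqref{resp}, $\E\lambda_1$ and $\E y_1$ vary by $O(n^{-0.52})$ over the
window. So their values at $A=a_n$ form a pair that is admissible throughout
the window. We fix this pair, for which $\omega=2a_n+\eta$. By \eqref{deriv} and
\eqref{fineconc}, $\tau$ varies by $O(n^{-0.70})$ and $\sigma_n$ by
$O(n^{-0.21})$. From now on $\tau$, $\sigma_n$ and $\gamma$ denote their values
at $A=a_n$. Then \eqref{apriori} and \eqref{resp} remain true, and since
$\E\tilde m=0$, \eqref{Wf} becomes
\begin{equation}\label{Wf2}
\omega-A=\gamma(z-\sK_n(A))+\tau A^{-1}+O(n^{-0.69}),\qquad\tau=a_n^2+O(\eta).
\end{equation}

\subsection{Derivation of the limiting equation}

Introduce the scaled variables
\[
\eps=(\sigma_n/n)^{1/3},\quad A=a_n-\eps W,\quad x_n=K_n(a_n),\quad
\zeta=n\eps(\lambda_1-x_n),\quad\ov=n\eps^2\gamma^{-1}[\Pi]\ge0 .
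\]
Subtracting from \eqref{Wf2} its value at $W=0$ gives
$\sK_n(A)=x_n+(A-a_n)^2/\sigma_n+O(n^{-0.69})$. That is,
\begin{equation}\label{Kquad}
D_n(W):=n\eps(\sK_n(A)-x_n)=W^2+o(1).
\end{equation}
Here and below $o(1)$ is uniform for bounded $W$.

\begin{lemma}
For bounded Lipschitz $\phi$ and bounded measurable $\psi$,
\begin{align}
\nabla_W\E\phi(\zeta)&=-\E\,\phi'(\zeta)\ov+o(1),\label{A}\\
r\,\E\psi(\zeta)&=\E\,\psi(\zeta)\Tr\big((D_n(W)-\zeta)\ov\big)
-\tfrac2\beta\dv_W\E\,\psi(\zeta)\ov+o(1).\label{B}
\end{align}
\end{lemma}

\begin{proof}
Since $\nabla\lambda_1=\Pi$, \eqref{A} is \eqref{resp} for $\Phi=\phi(\zeta)$,
with error $O(\eps n^{0.31})$. The trace of \eqref{W} with $\Phi=\psi(\zeta)$
and $h=\Pi$ is
\[
n^{-1}\Tr A^{-1}\,\E\psi=\E\,\psi\Tr\big((\sK-\lambda_1)[\Pi]\big)
+\E\,\psi\Tr(\tilde m[\Pi]).
\]
Multiply by $na_n$, and note that $na_n[\Pi]=n\eps\,\ov$. By \eqref{overlap},
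replacing $\tilde m$ by $m$ costs $O(n^{2/3}\eta^{3/2})=o(1)$. By \eqref{deriv},
$n\eps\,\E\psi\Tr(m\ov)=-\frac2\beta\dv_W\E\psi\ov$. This proves \eqref{B}.
\end{proof}

Let $F_n(\xi;W)=\PP_A(\zeta\le\xi)$, and let $F$ be a weak-$*$ limit along a
subsequence. For $\psi\in C_c^\infty(\R)$, \eqref{A} says that
\[
\E\,\psi(\zeta)\ov=\nabla_W\int\psi(\xi)F_n(\xi;W)\,d\xi+o(1).
\]
This applies also to $\xi\psi(\xi)$. Applied to a smooth majorant of $|\psi|$,
it shows that $\E|\psi|\Tr\ov$ is bounded in $L^1_{\rm loc}(dW)$, so $D_n$ may be
replaced by $W^2$ in the weak form of \eqref{B}. Since
$\E\psi=-\int\psi'F_n\,d\xi$, the limit of \eqref{B} is exactly \eqref{PDE} in
the sense of distributions. So $F$ is a smooth, bounded, invariant solution of
\eqref{PDE}.

For $\psi\ge0$, the last display and $\ov\ge0$ show that $\int\psi F_n\,d\xi$ is
nondecreasing in $W$ for the matrix order, up to $o(1)$. Hence $F$ is
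nondecreasing in $\xi$ and $W$. Comparing the value at $W$ with averages near
$W\pm\delta$, we also see that $F_n\to F$ locally uniformly along the
subsequence.

\subsection{The boundary conditions and proof of Theorem \ref{crit}}

\begin{lemma}\label{upper}
$F(\xi;W)\to1$ as $\xi\to\infty$ with $W$ bounded below.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be smooth and compactly supported on $\cH_r$. Let $\chi_1$ be
another such function, equal to $1$ on the support of $\chi$. For $\zeta>k$ and
$k$ large,
\[
\chi^3(D_n-\zeta)+\tfrac2\beta\nabla\chi^3\le-\zeta\chi^3/2+C\chi^2
\le C\zeta^{-2}\chi_1 .
\]
Integrate \eqref{B}, with $\psi=\mathbf 1_{\zeta>k}$, against $\chi^3$:
\[
r\int\chi^3\,\PP_A(\zeta>k)\,dW\le
C\int\chi_1\,\E\big(\zeta^{-2}\mathbf 1_{\zeta>k}\Tr\ov\big)\,dW+o(1).
\]
Apply \eqref{A} with $\phi'=\zeta^{-2}\mathbf 1_{\zeta>k}$ and $0\le\phi\le1/k$,
and integrate by parts in $W$. The right side is at most $C/k+o(1)$. So
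$\int\chi^3(1-F(k;W))\,dW\le C/k$. Choose $\chi$ supported below the given lower
bound on $W$ and use monotonicity.
\end{proof}

\begin{lemma}\label{lower}
For fixed $\xi$, $F(\xi;W)\to0$ as an eigenvalue of $W$ tends to $-\infty$ with
$W$ bounded above.
\end{lemma}

\begin{proof}
Let $x=x_n+(\xi+2)/(n\eps)$, $Q=(x-M)^{-1}$ and $s(x)=\tr Q$. Let
$\psi=\psi(\zeta)$ be a smooth cutoff, equal to $1$ for $\zeta\le\xi$ and to $0$
for $\zeta\ge\xi+1$. In \eqref{L} with $\Phi=\psi$ the last term is
$O(n^{-2/3})$, while $\tr AQ$ and $\tr Q^2$ are nonnegative. Hence
$\E\psi(s^2-\tr YQ)\le Cn^{-2/3}$. On the other hand, w.o.p.\ on the support of
$\psi$,
\begin{align*}
s^2-\tr YQ&=s^2-\omega s+\tr f+(z-x)\tr fQ\\
&=(s-a_n)^2-\sigma_n(x-x_n)+O(n^{-0.69}+\eta|s-a_n|).
\end{align*}
Here we used \eqref{fineconc}, \eqref{Wf2} at $W=0$, and the bound
$|\tr f(Q-G)|\le C|s-\tr G|$, which holds because $Q-G$ is semidefinite.
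Therefore
\[
\E\,\psi\,(s(x)-a_n)^2\le(C_\xi+o(1))\,\eps^2,
\]
where $C_\xi$ does not depend on the size $L$ of the window. The same holds at
$x'=x+1/(n\eps)$.

Let $\mathcal E$ be the event that $\zeta\le\xi$ and that both $s(x)$ and
$s(x')$ are within $k\eps$ of $a_n$. Then
$\PP_A(\mathcal E)\ge F_n(\xi;W)-2C_\xi k^{-2}-o(1)$. On $\mathcal E$,
\[
n^{-1}\tr Q^2\le2\eps\,(s(x)-s(x'))\le4k\eps^2 .
\]
Fix eigenvalues in $\mathcal E$, and let $\Gamma$ be an $n\times r$ matrix with
density proportional to $e^{-N|\Gamma|^2}$. The matrix $\Gamma^*Q\Gamma$ has
mean $s(x)$, and its entries have variance $O(n^{-1}\tr Q^2)$. So for some
$k'=k'(k)$ it lies within $k'\eps$ of $a_n$ with probability at least $1/2$.
Writing $Q^{1/2}\Gamma$ in polar form shows that the density of
$\Gamma^*Q\Gamma$ at $A$ is proportional to
$(\det A)^\nu e^{-Nx\Tr A}J(A,\lambda)$. So the integral of this function over
all $A>0$ is at most twice its integral over $|A-a_n|\le k'\eps$. Integrate this
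inequality over $\mathcal E$ with respect to $\PP_0$:
\[
\int\PP_A(\mathcal E)\,e^{\Psi_x(A)}\,dW\le2\int_{|W|\le k'}e^{\Psi_x(A)}\,dW .
\]
By \eqref{Psi} and \eqref{Kquad}, $\Psi_x(A)-\Psi_x(a_n)$ tends locally
uniformly to $\Psi(W):=\frac\beta2\Tr((\xi+2)W-W^3/3)$. Fatou's lemma gives, for
every $k$,
\[
\int\big(F(\xi;W)-2C_\xi k^{-2}\big)_+\,e^{\Psi(W)}\,dW<\infty .
\]
On the set $\{W':W\le W'\le W+1\}$ we have $F(\xi;W')\ge F(\xi;W)$. In the limit
of the lemma, $\Psi\to\infty$ uniformly on this set. Hence
$\limsup F(\xi;W)\le2C_\xi k^{-2}$, and $k$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Run the diffusion $W_t$ of (F2). By \eqref{PDE}, $F(\xi+rt;W_t)$ is a bounded
martingale up to the explosion time. Since $-W_t^2\le0$, the path is bounded
above on finite time intervals. At an explosion, therefore, an eigenvalue tends
to $-\infty$ with $W_t$ bounded above, and the martingale tends to $0$ by Lemma
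\ref{lower} and monotonicity in $\xi$. As $F\le1$, it follows that $F$ is at
most the probability of no explosion, which is $F_\beta$. So $F$ satisfies the
second boundary condition in (F1). It satisfies the first by Lemma \ref{upper}.
Hence $F=F_\beta$. Every subsequence has this limit, so $F_n\to F_\beta$ locally
uniformly. Since $n\eps=(\sigma_nn^2)^{1/3}$ and $\sigma_n\to\sigma$, the
theorem follows.
\end{proof}

\appendix
\section{The detailed proof of Proposition \ref{analytic}}\label{app}

\subsection{Analyticity}

Fix $A\in\cH_r$. Let $X_t$ be the stationary Langevin diffusion of $\PP_A$,
\[
dX_t=-(\nabla U(X_t)-A)\,dt+\sqrt{2/N}\,d\mathcal B_t,
\]
where $A$ acts on the first component. By convexity, two solutions driven by
the same noise approach each other at rate $e^{-c_0t}$. Let $T=(\log n)^2$, and
let $\mathcal G$ be the event that all components of $X_t$ have norm at most $C$
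for $t\le T$. It holds w.o.p.: apply Lemma \ref{basic} on a time grid of mesh
$n^{-2}$, and note that the oscillation of $X$ between grid points is
$O(n^{-1/2})$ in every $L^q$.

The field $\nabla U$ is polynomial, so it extends to the complexification of
$\cH_n^d$. For $B$ in the complexification of $\cH_r$, solve
\[
\dot h_t=-\big(\nabla U(X_t+h_t)-\nabla U(X_t)\big)+B,\qquad h_0=0 .
\]
On $\mathcal G$, while $|h_t|\le1$, we have
$\frac12\frac d{dt}|h|^2\le-c_0|h|^2+|B||h|+C|h|^3$. So there is $\delta>0$,
independent of $n$, such that on $\mathcal G$ the matrix $h_T$ is holomorphic in
$|B|<\delta$ and $|h_T|\le2|B|/c_0$. Let $\tilde\sR_n(A+B)$ be $\sR_n(A)$ plus
the mean of $\mathbf 1_{\mathcal G}$ times the corner of the first component of
$h_T$. These functions are holomorphic and uniformly bounded for $|B|<\delta$.

For real $B$, the process $X_t+h_t$ is the Langevin diffusion of $\PP_{A+B}$,
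and $|h_t|\le|B|/c_0$ on the whole probability space. At time $T$ its law is
within $C\sqrt n\,e^{-c_0T}$ of $\PP_{A+B}$ in Wasserstein distance. Hence
$\tilde\sR_n=\sR_n+O(n^{-D})$ at real points.

By \eqref{deriv} the functions $\sR_n$ are equi-Lipschitz, so along a
subsequence they converge locally uniformly to an equivariant function $\sR$.
By Vitali's theorem $\sR$ is real-analytic, and the derivatives of
$\tilde\sR_n$ converge to those of $\sR$.

\subsection{Decoupling of the entries of the source}

Let $A=\operatorname{diag}(\alpha_1,\dots,\alpha_r)$ and $i\ne j$. Let
$\mathcal J_t$ be the propagator of $\dot h=-\Hess U(X_s)h$ from time $T-t$ to
time $T$, so that $\|\mathcal J_t\|\le e^{-c_0t}$. With $E_{ii}$ the matrix
unit in the first component,
\[
\partial_{\alpha_j}(\tilde\sR_n)_{ii}(A)
=\int_0^T\E\big(\mathbf 1_{\mathcal G}\av{E_{ii},\mathcal J_tE_{jj}}\big)\,dt .
\]
We claim that this tends to $0$. By dominated convergence we may fix $t$. On
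$\mathcal G$ the Dyson series of $\mathcal J_t$ converges uniformly in $n$. The
Hessian of $U=\Tr V$ is a finite sum of left and right multiplications by
monomials. So each term of the series contributes a finite sum of time integrals
of products $u_{ij}u'_{ji}$, where $u$ and $u'$ are words in the matrices $X_s$
at finitely many times in $[T-t,T]$.

Changing the sign of the $i$th basis vector preserves the law of the process, so
$\E u_{ij}=0$. By contractivity, the matrices in $u$ are $C_t$-Lipschitz
functions of $X_{T-t}$ and of the rescaled noise, in the Cameron--Martin norm.
The Poincar\'e inequalities for $\PP_A$ and for Wiener measure give
$\E|u_{ij}|^2=O(1/n)$, and likewise for $u'_{ji}$. This proves the claim.

Thus for diagonal $A$ the matrix $\sR(A)$ is diagonal, and its $i$th entry
depends on $\alpha_i$ only. By equivariance $\sR(A)=R(A)$ for a single
real-analytic function $R$. Its derivative at $aI_r$ is multiplication by
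$R'(a)$. Taylor expansion of $\tilde\sR_n$ at $aI_r$ now gives
\eqref{expand}.\qed

\end{document}
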